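\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\rk}{rk}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Extension complexity in bounded dimension\\ via random blowups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The extension complexity of a polytope $P$ is the least number of facets of a
polytope that projects onto $P$. Let $\xc(d,n)$ be its maximum over polytopes
with dimension at most $d$ and at most $n$ vertices. We prove that
\[
\Omega\Big(\frac{n^{1-C/\sqrt d}}{\log^{8}n}\Big)\le \xc(d,n)\le n
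\]
for all $d,n\ge2$, where $C$ is an absolute constant. Thus for every
$\varepsilon>0$ there are $n$-vertex polytopes of bounded dimension with
extension complexity at least $n^{1-\varepsilon}$. Likewise, there are
$n\times n$ matrices of bounded rank with nonnegative rank at least
$n^{1-\varepsilon}$. This strengthens theorems of Kwan, Sauermann, and Zhao and
of Balla, in which the dimension grows with $n$. In fixed dimension, the
previous lower bounds were of order $\sqrt n$.
\end{abstract}

\section{Introduction}
The \emph{extension complexity} $\xc(P)$ of a polytope $P$ is the least number
of facets of a polytope that has $P$ as an affine image. It measures the size of
the smallest linear program describing $P$. We write $\xc(d,n)$ for the largest
extension complexity of a polytope with dimension at most $d$ and at most $n$
vertices. Every such polytope is an image of a simplex with $n$ facets, so
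$\xc(d,n)\le n$. A basic question is how much better one can always do when $d$
is fixed.

For polygons, it is known that
\[
\Omega(n^{1/2})\le \xc(2,n)\le O(n^{2/3}),
\]
by results of Fiorini, Rothvo\ss, and Tiwary \cite{FiRoTi} and of Shitov
\cite{Sh}, respectively. Padrol \cite{Pa} extended the lower bound to generic
polytopes of any dimension, where it has order $\sqrt{dn}$. Kwan, Sauermann, and
Zhao \cite{KwSaZh} showed that $\sqrt n$ is the true order of growth for the
convex hull of $n$ random points on a sphere of any fixed dimension. To our
knowledge, it has remained open whether $\xc(d,n)=O_d(\sqrt n)$ for every fixed
$d$, and even whether $\xc(d,n)=O_d(n^{c})$ for some $c<1$ independent of $d$.

By a theorem of Yannakakis \cite{Ya}, these questions can be phrased in terms of
matrix factorizations.

\begin{definition}
The \emph{nonnegative rank} $\rk_+(M)$ of a nonnegative matrix $M$ is the least
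number of nonnegative rank-one matrices whose sum is $M$.
\end{definition}

A nonnegative $n\times n$ matrix $M$ of rank at most $d+1$ satisfies
$\rk_+(M)\le\xc(d,n)$. Kwan, Sauermann, and Zhao answered a question of Hrube\v s
\cite{Hr12} by finding $n\times n$ matrices for which the ratio of the two ranks
is $n^{1-o(1)}$. They deduced that the trivial bound is nearly attained if the
dimension is allowed to grow.

\begin{theorem}\label{thm:ksz}
(Kwan, Sauermann, and Zhao \cite{KwSaZh}.) There is a function $d=n^{o(1)}$ for
which $\xc(d,n)=n^{1-o(1)}$.
\end{theorem}

Balla later gave a different construction, based on random sets of nearly
orthogonal vectors, with better error terms.

\begin{theorem}\label{thm:balla}
(Balla \cite{Ba}.) There is a function $d=\exp(O(\sqrt{\log n\log\log n}))$ for
which $\xc(d,n)\ge n/d$.
\end{theorem}

We show that a constant dimension suffices to reach any exponent less than $1$.
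This gives a negative answer to both of the questions above.

\begin{theorem}\label{thm:main}
For all $d,n\ge2$, there is a nonnegative $n\times n$ matrix $M$ of rank at most
$d+1$ such that
\begin{equation}\label{eq:main}
\xc(d,n)\ge\rk_+(M)\ge\Omega\Big(\frac{n^{1-C/\sqrt d}}{\log^{8}n}\Big),
\end{equation}
where $C$ and the implicit constant are absolute.
\end{theorem}

In particular, Theorem~\ref{thm:ksz} holds for every function $d$ that tends to
infinity, however slowly, and Theorem~\ref{thm:balla} holds with $d$
polylogarithmic. Our value of $C$ is large, so (\ref{eq:main}) says nothing new
in small dimensions. We also do not determine whether $\xc(d,n)=n^{1-o(1)}$ for
a single fixed $d$.

The proof follows a strategy that He and Wigderson \cite{HeWi} used for
multicolor Ramsey numbers, building on work of Alon and R\"odl \cite{AlRo} and
of Mubayi and Verstra\"ete \cite{MuVe}. They pull a pseudorandom graph back
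along a uniformly random map, and they control this \emph{random blowup} by
counting independent tuples in the original graph. We take a random blowup of a
matrix, an operation which cannot increase its rank. The role of
pseudorandomness is played by the following one-sided condition.

\begin{definition}
Let $X$ and $Y$ be finite sets. A matrix $W\colon X\times Y\to[-1,1]$ is
\emph{$\mu$-small} if $\E[W\one_{A\times B}]\le\mu$ for all $A\subseteq X$ and
$B\subseteq Y$, where the expectation is over a uniformly random entry.
\end{definition}

In place of the count of independent tuples, we use a weighted form of the
Alon--R\"odl lemma. An unweighted bipartite form was used by Haviv, Mattheus,
Milojevi\'c, and Wigderson \cite{HaMaMiWi} to construct nearly orthogonal sets
over finite fields.

\begin{lemma}\label{lem:tuples}
Let $W\colon X\times Y\to[-1,1]$ be $n^{-8}$-small, let $0<\lambda\le\frac12$,
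and put $U=\lambda^{-1}\ln(1+\lambda W)$, entrywise. Call
$(x_1,\ldots,x_t)\in X^t$ \emph{good} if there is a set $I\subseteq[t]$ with
$|I|\ge t/2$ such that
\[
\sum_{i\in I}U(x_i,y)\le\frac{4\ln n}{\lambda}
\]
for all but at most $2n^{-4}|Y|$ elements $y\in Y$. If $1\le t\le n$, then at
most $(2n^{-3/2}|X|)^t$ tuples in $X^t$ fail to be good.
\end{lemma}

Section~\ref{sec:proof} establishes the second inequality in (\ref{eq:main}).
The two appendices contain the proof of Lemma~\ref{lem:tuples} and the standard
argument for the first inequality.

\section{The Proof}\label{sec:proof}

The obstacle to working in bounded rank is that the usual hard matrices need
more rank as they grow. The standard example \cite{FiMaPoTiWo} is
$(\langle x,y\rangle-1)^2$ with $x,y\in\{0,1\}^N$. Its nonnegative rank is
exponential in $N$, but its rank is of order $N^2$.

Our starting point is that the hardness of such matrices survives if
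$\langle x,y\rangle$ is replaced by $x^{\mathsf T}Gy$, where $G$ has ones on the
diagonal and entries that decay quickly below it. The entries above the diagonal
may be large. This freedom lets $G$ have small rank, since the matrix
$(q^{j-i})_{i,j}$ has rank one. The resulting hard matrix has far too many rows
and columns, and the random blowup will remove this excess.

The first lemma is a relative of Razborov's corruption lemma for set
disjointness \cite{Ra}, which was applied to extension complexity in
\cite{BrFiPoSt,FiMaPoTiWo}. Its proof uses the direct-sum method of information
complexity \cite{BaJaKuSi,BrMo}, conditioning on a prefix of $x$ and a suffix of
$y$ as in \cite{BaBrChRa}. Inner products of long integers in bounded dimension
have also been used to separate sign-rank from discrepancy \cite{HaHoLo}.

\begin{lemma}\label{lem:matrix}
Let $q=3\cdot10^5$, let $k,m\ge1$ be integers, and let $X=Y=\{0,1\}^{km}$. There
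are a matrix $M\colon X\times Y\to[0,1]$ of rank at most $\binom{k+2}{2}$ and a
$2^{-km/10^4}$-small matrix $W\colon X\times Y\to[-1,1]$ whose entrywise product
satisfies
\[
\E[WM]\ge\Omega\big((kq^m)^{-3}\big).
\]
\end{lemma}

\begin{proof}
Put $N=km$, $\Lambda=kq^m$, and $\delta=3/q=10^{-5}$. Split $[N]$ into $k$
blocks of $m$ consecutive integers. Let $G_{ij}=q^{j-i}$ if $i$ and $j$ lie in
the same block, and let $G_{ij}=0$ otherwise. Then $G$ has rank $k$. Define
\[
F(x,y)=\sum_{i,j}G_{ij}x_iy_j .
\]
Each block contributes at most $q^{m-1}(1-1/q)^{-2}\le 3q^{m-1}$, so
$0\le F\le\delta\Lambda$. Choose a real number $\theta$ maximizing
$p=\Pr[\theta\le F\le\theta+\delta]$, where $(x,y)$ is uniform in $X\times Y$.
The range of $F$ is covered by $\Lambda$ intervals of length $\delta$, so
$p\ge1/\Lambda$. We take
\[
M(x,y)=\Lambda^{-2}\big(F(x,y)-\theta-1\big)^2 .
\]
Since $-\delta\le\theta\le\delta\Lambda$, the entries of $M$ lie in $[0,1]$. We
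can write $F(x,y)-\theta-1=\langle u(x),v(y)\rangle$ with
$u(x),v(y)\in\mathbb R^{k+1}$. Every column of $M$ is then a quadratic form in
$u(x)$, so $M$ has rank at most $\binom{k+2}{2}$.

Next, consider the subsets
\[
Q=\{\theta\le F\le\theta+\delta\},\qquad
Q_0=\{|F-\theta|\le6\delta\},\qquad
Q_1=\{|F-\theta-1|\le6\delta\}
\]
of $X\times Y$, and set
\[
W=\frac{\delta}{80}\one_Q-\delta^2\one_{Q_0}-\one_{Q_1}.
\]
As $Q_0$ and $Q_1$ are disjoint, $W$ takes values in $[-1,1]$. By the choice of
$\theta$, each of $Q_0$ and $Q_1$ has density at most $12p$. Hence
\[
\Lambda^2\,\E[WM]\ge
p\Big(\frac{\delta(1-\delta)^2}{80}-12\delta^2(1+6\delta)^2-12(6\delta)^2\Big)
\ge\frac{p\delta}{200}\ge\frac{\delta}{200\Lambda},
\]
which is the required bound on $\E[WM]$.

To see that $W$ is small, fix a rectangle $R=A\times B$. If $R\cap Q$ has
density at most $2^{-N/10^4}$, then $\E[W\one_R]\le2^{-N/10^4}$. We assume that
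its density is larger, and prove that
\begin{equation}\label{eq:corruption}
|R\cap Q|\le80\big(\delta|R\cap Q_0|+\delta^{-1}|R\cap Q_1|\big).
\end{equation}
This says exactly that $\E[W\one_R]\le0$.

From now on, let $(x,y)$ be uniform in $R\cap Q$, and let $H$ denote entropy in
bits. We have $H(x,y)\ge(2-10^{-4})N$, so $H(x\mid y)$ and $H(y\mid x)$ are both
at least $(1-10^{-4})N$. Expand the first by the chain rule from left to right,
and the second from right to left. This gives a coordinate $a\in[N]$ with
\[
H(x_a\mid x_{<a},y)+H(y_a\mid y_{>a},x)\ge2-2\cdot10^{-4}.
\]
Each of the two terms is at most $1$, and hence at least $1-2\cdot10^{-4}$.
Write $\xi=\Pr[x_a=1\mid x_{<a},y]$ and $\zeta=\Pr[y_a=1\mid y_{>a},x]$. A bit
with mean $z$ has entropy at most $1-2(z-\frac12)^2$, so the Cauchy--Schwarz
inequality gives
\begin{equation}\label{eq:bias}
\E|\xi-\tfrac12|\le0.01\qquad\text{and}\qquad\E|\zeta-\tfrac12|\le0.01.
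\end{equation}

Given $(x,y)$, draw $x'$ from the conditional distribution of $x$ given
$(x_{<a},y)$. Independently, draw $y'$ from the conditional distribution of $y$
given $(y_{>a},x)$. Then $x'_{<a}=x_{<a}$ and $y'_{>a}=y_{>a}$, and each of
$(x',y)$ and $(x,y')$ is uniform in $R\cap Q$. Let $\mathcal E$ be the event
that $x_a=y_a=0$ and $x'_a=y'_a=1$. By (\ref{eq:bias}), we have
$\Pr[y_a=0]\ge0.49$ and
\[
\Pr[x_a=y_a=0]=\E[(1-y_a)(1-\xi)]\ge\frac{0.49}{2}-0.01=0.235.
\]
Since $|\xi\zeta-\frac14|\le|\xi-\frac12|+|\zeta-\frac12|$, it follows that
\begin{equation}\label{eq:event}
\Pr[\mathcal E]=\E[(1-x_a)(1-y_a)\xi\zeta]\ge\frac{0.235}{4}-0.02>\frac1{32}.
\end{equation}

We now use the shape of $G$. Split the sum defining $F$ into the terms with
$j>a$, those with $j\le a$ and $i<a$, and those with $j\le a\le i$. This gives
an identity
\begin{equation}\label{eq:split}
F(x,y)=L(x,y_{>a})+L'(x_{<a},y)+x_ay_a+e(x,y),
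\end{equation}
valid on all of $X\times Y$. Here $L$ and $L'$ are the first two partial sums,
and $e$ consists of the terms of the third other than $x_ay_a$. Since
$q^{j-i}=q^{-(i-a)}q^{-(a-j)}$, we have
\[
0\le e(x,y)\le(1-1/q)^{-2}-1\le\delta.
\]
Define the \emph{label} of $(x,y)$ to be
$(x_{<a},\,y_{>a},\,\lfloor L(x,y_{>a})/\delta\rfloor)$. For a label
$\tau=(\sigma,\sigma',s)$ and $b\in\{0,1\}$, let
\begin{align*}
A_b^\tau&=\{z\in A: z_{<a}=\sigma,\ z_a=b,\ |L(z,\sigma')-s\delta|\le3\delta\},\\
B_b^\tau&=\{z\in B: z_{>a}=\sigma',\ z_a=b,\ |L'(\sigma,z)-(\theta-s\delta)|\le2\delta\}.
\end{align*}
By (\ref{eq:split}), we have $A_b^\tau\times B_b^\tau\subseteq R\cap Q_b$. A
pair in this product determines $\sigma$ and $\sigma'$, and it confines the
integer $s$ to an interval of length $4$. Therefore
\begin{equation}\label{eq:overlap}
\sum_\tau|A_b^\tau||B_b^\tau|\le5|R\cap Q_b|\qquad\text{for }b\in\{0,1\}.
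\end{equation}

Suppose that $\mathcal E$ occurs and that $(x,y)$ has label
$\tau=(\sigma,\sigma',s)$. The pairs $(x,y)$, $(x,y')$, and $(x',y)$ all lie in
$Q$, and in each of them the product of the $a$-th coordinates is zero. By
(\ref{eq:split}), each satisfies $|L+L'-\theta|\le\delta$. As
$|L(x,\sigma')-s\delta|\le\delta$, we have $x\in A_0^\tau$, and the first two
pairs show that $y\in B_0^\tau$ and $y'\in B_1^\tau$. The third pair then shows
that $x'\in A_1^\tau$. In particular,
\[
(x',y)\in A_1^\tau\times B_0^\tau\qquad\text{and}\qquad
(x,y')\in A_0^\tau\times B_1^\tau .
\]
Let $p_\tau$ be the probability that $\mathcal E$ occurs and $(x,y)$ has label
$\tau$. Since $(x',y)$ and $(x,y')$ are uniform in $R\cap Q$, the quantity
$p_\tau|R\cap Q|$ is at most $|A_1^\tau||B_0^\tau|$ and at most
$|A_0^\tau||B_1^\tau|$. Taking the geometric mean,
\[
p_\tau|R\cap Q|\le\sqrt{|A_0^\tau||B_0^\tau|\cdot|A_1^\tau||B_1^\tau|}
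\le\frac12\big(\delta|A_0^\tau||B_0^\tau|+\delta^{-1}|A_1^\tau||B_1^\tau|\big).
\]
Summing over $\tau$ and applying (\ref{eq:event}) and (\ref{eq:overlap}) gives
(\ref{eq:corruption}).
\end{proof}

The next lemma shrinks $M$ to size $n\times n$ while keeping its nonnegative
rank close to $n$. Its last step is the hyperplane separation bound of Fiorini
(see \cite{Ro}). For comparison, Hrube\v s \cite{Hr24} showed that every matrix
of nonnegative rank $r$ has a submatrix with at most $r^3$ rows and columns
whose nonnegative rank is $r$ up to logarithmic factors. We cannot afford a
polynomial loss of this kind, and the matrix $W$ is what lets us avoid it.

\begin{lemma}\label{lem:blowup}
Let $n\ge2$ and $M\colon X\times Y\to[0,1]$. If there is an $n^{-8}$-small
matrix $W$ with $\E[WM]\ge\gamma>0$, then there are maps $f\colon[n]\to X$ and
$g\colon[n]\to Y$ such that the $n\times n$ matrix $M(n)$ with entries
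$M(f(i),g(j))$ satisfies
\[
\rk_+(M(n))\ge\Omega\Big(\frac{\gamma^2n}{\log^2n}\Big).
\]
\end{lemma}

\begin{proof}
Since $M$ has a positive entry, we can always achieve $\rk_+(M(n))\ge1$. We may
therefore assume that $\gamma^2n$ exceeds a large absolute constant. As
$\gamma\le1$, so does $n$. Put
\[
\lambda=\frac\gamma2,\qquad U=\frac{\ln(1+\lambda W)}{\lambda},\qquad
K=\frac{4(\log_2n+1)\ln n}{\lambda}.
\]
Choose $f$ and $g$ independently and uniformly at random, and write
$U_{ij}=U(f(i),g(j))$ and $M_{ij}=M(f(i),g(j))$.

We first show that with probability $1-O(n^{-1/2})$,
\begin{equation}\label{eq:rectangles}
\sum_{i\in I}\sum_{j\in J}U_{ij}\le K(|I|+|J|)
\qquad\text{for all }I,J\subseteq[n].
\end{equation}
For a nonempty set $I\subseteq[n]$, the tuple $(f(i))_{i\in I}$, listed in
increasing order of $i$, is uniformly random. By Lemma~\ref{lem:tuples}, the
probability that one of these tuples is not good is at most
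\[
\sum_{t\ge1}n^t(2n^{-3/2})^t=O(n^{-1/2}).
\]
Fix an $f$ for which all of them are good. Call $y\in Y$ \emph{heavy} for $I$ if
$\sum_{i\in I}U(f(i),y)>K$. Apply the definition of a good tuple to $I$, remove
the subset that it provides, and repeat on what is left. This partitions $I$
into at most $\log_2n+1$ parts. If $y$ is heavy for $I$, then the sum over some
part exceeds $4\lambda^{-1}\ln n$. So the proportion of $Y$ that is heavy for
$I$ is at most $2n^{-4}(\log_2n+1)\le n^{-3}$.

Over the choice of $g$, the probability that for some nonempty $I$ there are at
least $|I|$ indices $j$ with $g(j)$ heavy for $I$ is thus at most
\[
\sum_{t\ge1}n^t\cdot n^t\cdot n^{-3t}=O(n^{-1}).
\]
Outside this event, whenever $1\le|I|\le|J|$ there is a $j\in J$ with
$\sum_{i\in I}U_{ij}\le K$. The transpose of $W$ is also $n^{-8}$-small, so with
probability $1-O(n^{-1/2})$ the same holds with rows and columns exchanged. When
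both statements hold, we can delete a row or a column of sum at most $K$ from
every nonempty submatrix of $(U_{ij})$. Then (\ref{eq:rectangles}) follows by
induction on $|I|+|J|$.

Next, for $|z|\le\frac12$ we have $\ln(1+z)\ge z-z^2$ and $|\ln(1+z)|\le2|z|$.
Hence $U\ge W-\lambda$ and $|U|\le2$. The random variable
\[
Z=\frac1{n^2}\sum_{i,j}U_{ij}M_{ij}
\]
therefore has mean $\E[UM]\ge\gamma/2$. Two of its terms are independent unless
they share a row or a column, so its variance is at most $8/n$. By Chebyshev's
inequality, $Z\ge\gamma/4$ with probability at least $1-128/(\gamma^2n)$. We may
thus fix $f$ and $g$ for which $Z\ge\gamma/4$ and (\ref{eq:rectangles}) both
hold.

Write $M(n)$ as a sum of $r$ nonnegative rank-one matrices. Each has entries at
most $1$, so it has the form $(\alpha_i\beta_j)$ with
$\alpha,\beta\in[0,1]^n$. Such a matrix is a convex combination of indicator
matrices of sets $I\times J$, so (\ref{eq:rectangles}) gives
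$\sum_{i,j}U_{ij}\alpha_i\beta_j\le2Kn$. Adding these $r$ inequalities yields
$\gamma n^2/4\le2Knr$. Hence $r\ge\gamma n/(8K)=\Omega(\gamma^2n/\log^2n)$.
\end{proof}

It remains to combine the two lemmas.

\begin{proof}[Proof of the second inequality in Theorem~\ref{thm:main}.]
Let $k$ be the largest integer with $\binom{k+2}{2}\le d+1$ and $k\le\log_2n$.
Since $d,n\ge2$, we have $k\ge1$. By maximality, either
$6k^2\ge\binom{k+3}{2}>d$ or $2k>\log_2n$. In both cases,
$n^{1/k}\le4n^{3/\sqrt d}$.

Apply Lemma~\ref{lem:matrix} with
\[
m=\Big\lceil\frac{8\cdot10^4\log_2n}{k}\Big\rceil.
\]
We obtain a matrix $M$ of rank at most $d+1$ and an $n^{-8}$-small matrix $W$
with $\E[WM]\ge\gamma$, where $\gamma=\Omega(k^{-3}q^{-3m})$. The matrix $M(n)$
given by Lemma~\ref{lem:blowup} is nonnegative and has rank at most $d+1$,
because it arises from $M$ by deleting and repeating rows and columns. It
satisfies
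\[
\rk_+(M(n))\ge\Omega\Big(\frac{n}{k^6q^{6m}\log^2n}\Big).
\]
Finally, $k\le\log_2n$ and $q^{6m}\le q^6n^{C_0/k}=O(n^{3C_0/\sqrt d})$, where
$C_0=48\cdot10^4\log_2q$. So $M(n)$ is the required matrix, with $C=3C_0$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:tuples}}\label{apx:tuples}
As in \cite{AlRo,HeWi}, we reveal the tuple one entry at a time and identify a
small exceptional set at each step. Instead of a shrinking set of candidate
vertices, we keep track of multiplicative weights on $Y$.

\begin{proof}[Proof of Lemma~\ref{lem:tuples}.]
Given $(x_1,\ldots,x_t)$, we define positive functions $w_0,\ldots,w_t$ on $Y$,
starting from $w_0\equiv1$. At step $i$, let
\[
Y_i=\{y\in Y:w_{i-1}(y)\le n^4\},\qquad
T_i=\Big\{x\in X:\E_y\big[w_{i-1}(y)\one_{Y_i}(y)W(x,y)\big]>\frac1n\Big\},
\]
where $y$ is uniform in $Y$. If $x_i\notin T_i$ and $y\in Y_i$, put
$w_i(y)=w_{i-1}(y)(1+\lambda W(x_i,y))$. In all other cases, put
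$w_i(y)=w_{i-1}(y)$.

The set $T_i$ depends only on $x_1,\ldots,x_{i-1}$. The function
$n^{-4}w_{i-1}\one_{Y_i}$ takes values in $[0,1]$, so it is a convex combination
of indicator functions. Since $W$ is $n^{-8}$-small,
\[
\frac{|T_i|}{|X|}\cdot\frac1n
\le\E_{x,y}\big[\one_{T_i}(x)w_{i-1}(y)\one_{Y_i}(y)W(x,y)\big]
\le n^4\cdot n^{-8}.
\]
That is, $|T_i|\le n^{-3}|X|$.

Let $I=\{i\in[t]:x_i\notin T_i\}$. Each step raises the average weight by at
most $1/n$, so $\E_y[w_t(y)]\le2$. By Markov's inequality, all but at most
$2n^{-4}|Y|$ elements $y$ satisfy $w_t(y)\le n^4$. A weight never changes after
it exceeds $n^4$, so each such $y$ belongs to every $Y_i$. For these $y$,
\[
\lambda\sum_{i\in I}U(x_i,y)=\ln w_t(y)\le4\ln n .
\]
Hence the tuple is good unless $x_i\in T_i$ for more than $t/2$ indices $i$.

There are at most $2^t$ choices for this set of indices. Once it is chosen,
there are at most $n^{-3}|X|$ choices for $x_i$ at each index in the set, and at
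most $|X|$ at every other index. The number of tuples that are not good is
therefore at most $2^tn^{-3t/2}|X|^t$.
\end{proof}

\section{The first inequality in Theorem~\ref{thm:main}}\label{apx:polytope}
The \emph{slack matrix} of a polytope has a row for each vertex and a column for
each facet, and each entry is the slack of the vertex in the inequality defining
the facet. Yannakakis's theorem \cite{Ya} (see also \cite{FiMaPoTiWo}) states
that the extension complexity of a polytope of dimension at least $1$ equals the
nonnegative rank of its slack matrix. The following deduction is known; compare
\cite{Ba,KwSaZh}.

\begin{proof}[Proof of the first inequality in Theorem~\ref{thm:main}.]
Let $M$ be a nonnegative $n\times n$ matrix of rank $\rho\le d+1$. If
$\rho\le1$, then $\rk_+(M)\le1\le\xc(d,n)$, so assume that $\rho\ge2$. Delete
the zero rows and scale each remaining row to have sum $1$. This changes neither
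the rank nor the nonnegative rank. The convex hull $P$ of the rows has at most
$n$ vertices and has dimension $\rho-1$, which lies between $1$ and $d$.

Let $S$ be the slack matrix of $P$. Each row of $M$ is a convex combination of
the vertices of $P$. Each coordinate function is affine and nonnegative on $P$,
so by Farkas's lemma it agrees on $P$ with a nonnegative combination of the
facet slacks. (No constant term is needed, since on a polytope of positive
dimension the constant function $1$ is itself such a combination.) Thus $M=DSE$
for nonnegative matrices $D$ and $E$, and
\[
\rk_+(M)\le\rk_+(S)=\xc(P)\le\xc(d,n).\qedhere
\]
\end{proof}

\end{document}
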